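\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}{Definition}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\WF}{\operatorname{WF}_a}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{On unconditional unique continuation estimates for waves and applications to spectral controllability}
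\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Without geometric control, the general stability estimates for the unique continuation of waves require an a priori bound on the solution. We ask whether this bound can be dropped at the price of an exponentially weak norm. By duality, we ask whether eigenfunctions and analytic states are \emph{exactly} controllable. On flat tori and boxes we prove that this is so for every open observation set, with the weight $e^{-A\sqrt{-\Delta}/T}$, which is sharp in the time $T$. In an ellipse, on the contrary, there are discs from which no nonzero analytic state is controllable in any time. Among closed analytic manifolds of nonpositive curvature, eigenfunctions are controllable from every open set if and only if the manifold is flat. Both phenomena come from the analytic singularities that a compactly supported control has to emit.
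\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

This paper is about the role of the a priori bound in quantitative unique continuation for waves. Throughout, $\M$ has dimension $n\ge2$. It is a closed connected real-analytic Riemannian manifold, a Euclidean box, or a planar ellipse. In the last two cases we impose Dirichlet conditions. We write $\Box=\p_t^2-\Delta$ and $\Lambda=\sqrt{-\Delta}$. A \emph{wave} is a solution of $\Box u=0$ on $\R\times\M$, and $\HH^s$ is the space of waves with
\[
\|u\|_{\HH^s}^2=\|\langle\Lambda\rangle^su(0)\|_{L^2}^2+\|\langle\Lambda\rangle^{s-1}\p_tu(0)\|_{L^2}^2<\infty .
\]
A wave $v$ is called \emph{analytic} if $e^{\theta\Lambda}v\in\HH^1$ for some $\theta>0$. The simplest examples are the normal modes $e^{\pm i\lambda t}\psi(x)$ with $\Lambda\psi=\lambda\psi$.

Let $\omega\subset\M$ be open and nonempty, and let $\C_T=(-T,T)\times\omega$. A wave is determined by its restriction to $\C_T$ when $T>\mathcal L(\M,\omega)=\sup_x\dist(x,\omega)$. This is the Holmgren--John theorem \cite{Joh49}, extended by Tataru \cite{Tat95} to non-analytic metrics. Its stability was studied by Lebeau \cite{Leb92}, Robbiano \cite{Rob95} and Bosi--Kurylev--Lassas \cite{BKL16}. For smooth metrics the optimal form is due to Laurent--L\'eautaud \cite{LL19}, see also \cite[Section 1.2]{LL21}:
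\begin{equation}\label{cond}
\|u\|_{\HH^0}\le Ce^{\kappa\mu}\|u\|_{L^2(\C_T)}+\frac1\mu\|u\|_{\HH^1},\qquad\mu\ge\mu_0 .
\end{equation}
Our starting point is the work of Filippas--Oksanen \cite{FO25a}. They bound the blowup of the constants in such an estimate near the maximal domain of unique continuation, and they apply this to the Boundary Control method in \cite{FO25b}.

All these estimates are \emph{conditional}. Without a bound on $\|u\|_{\HH^1}$ they say nothing, not even about a single Fourier coefficient of $u$. The natural unconditional statement is
\begin{equation}\label{uncond}
\|e^{-\theta\Lambda}u\|_{\HH^0}\le C\|u\|_{L^2(\C_T)},\qquad u\in\HH^0 .
\end{equation}
It implies \eqref{cond} for every $\kappa>\theta$, see \cite[Section 2.4]{LL21}.

The gap between the two estimates is the gap between approximate and exact control. For a source $f$ with compact support, set
\[
Ef(t)=\int_\R\frac{\sin((t-s)\Lambda)}{\Lambda}f(s)\,ds .
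\]
This is the wave left behind by $f$ when the system is initially at rest. We say that $v$ is \emph{reachable} from $\C_T$ if $v=Ef$ for some $f\in L^2(\C_T)$. Integration by parts gives
\begin{equation}\label{duality}
\iint fu\,dt\,dx=\sigma(Ef,u),\qquad \sigma(v,u)=\int_\M(\p_tv\,u-v\,\p_tu)\,dx,
\end{equation}
and $\sigma$ identifies $\HH^1$ with the dual of $\HH^0$. Hence $v$ is reachable if and only if $|\sigma(v,u)|\le C\|u\|_{L^2(\C_T)}$ for all $u$, compare \cite{Har04}. In particular, \eqref{uncond} says that every wave in $e^{-\theta\Lambda}\HH^1$ is reachable. The weaker property that all normal modes are reachable is called \emph{spectral controllability}.

Under the geometric control condition of Bardos--Lebeau--Rauch \cite{BLR92}, \eqref{uncond} holds with $\theta=0$. Without this condition, the positive results that we know in this setting rely on a separation of variables adapted to the observation set. They are due to Haraux \cite{Har90} for strips in a rectangle, and to Allibert \cite{All98,All99} for surfaces of revolution and cylinders. To our knowledge, it was not known whether spectral controllability holds in large time from an arbitrary open set, even for a small disc in a square.

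\subsection{Main results and comments}

The answer turns out to depend on the geometry of $\M$. In flat geometries it is positive.

\begin{thm}[Unconditional estimate from any open set]\label{thm_flat}
Let $\M$ be a closed flat manifold or a box, and let $\omega$ be any nonempty open subset. There exist $T_0,A>0$ such that for every $T\ge T_0$ one has
\[
\|e^{-\frac AT\Lambda}u\|_{\HH^0}\le C_T\|u\|_{L^2(\C_T)},\qquad u\in\HH^0 .
\]
In particular, all normal modes are reachable from $\C_{T_0}$, and every analytic wave is reachable in finite time.
\end{thm}

In general the answer is negative, and it is so for all analytic targets at once.

\begin{thm}[No analytic wave is reachable]\label{thm_neg}
Assume that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $\M$ is an ellipse other than a disc, and $p$ is any interior point off the major axis.
\item $\M$ is closed, nonpositively curved and not flat, and $p$ is any point outside a certain meagre set.
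\item $\M$ is closed and has a hyperbolic closed geodesic, and $p$ is suitably chosen.
\end{enumerate}
Let $\omega=B(p,r)$ with $r$ small enough. Then, whatever $T>0$, no nonzero analytic wave is reachable from $\C_T$. Moreover, for all $T,\theta>0$ and $u\in\HH^0$ there are $u_j\in\HH^0$ such that
\[
\|u_j\|_{L^2(\C_T)}\to0,\qquad\|e^{-\theta\Lambda}(u_j-u)\|_{\HH^0}\to0 .
\]
\end{thm}

In these situations the observation determines the wave as soon as $T>\mathcal L(\M,\omega)$, but no Fourier coefficient depends continuously on it. Equivalently, the cost of approximate control blows up for \emph{every} nonzero analytic target as the error tends to zero. Case (iii) includes the metrics $dx^2+(1+\ve\cos2\pi x)^2dy^2$ on $\R^2/\Z^2$. Thus Theorem \ref{thm_flat} is destroyed by arbitrarily small analytic perturbations.

The two theorems together settle the question in nonpositive curvature.

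\begin{cor}[Rigidity]\label{cor_rig}
For a closed analytic manifold of nonpositive sectional curvature, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item The manifold is flat.
\item For every nonempty open $\omega$, estimate \eqref{uncond} holds for some $T$ and $\theta$.
\item For every nonempty open $\omega$, at least one nonzero analytic wave is reachable in some time.
\end{enumerate}
\end{cor}

Theorem \ref{thm_flat} follows from a general principle which removes the a priori bound. Its geometric hypothesis involves only an $(n-1)$-parameter family of geodesics.

\begin{definition}
An open set $\omega$ with smooth boundary has the \emph{return property} if every geodesic that leaves $\omega$ orthogonally to $\p\omega$ meets $\omega$ at some later time.
\end{definition}

\begin{thm}[Removing the a priori bound]\label{thm_gen}
Let $\M$ be closed, let $\omega$ have the return property, and let $\omega_0\Subset\omega$ be open and nonempty. There exist $T_1,\kappa_0>0$ such that the following holds. Suppose that for some $T,C>0$ and $0<\kappa\le\kappa_0$,
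\begin{equation}\label{lowfreq}
\|u\|_{\HH^0}\le Ce^{\kappa\nu}\|u\|_{L^2((-T,T)\times\omega_0)}
\quad\text{for all $\nu>0$ and all waves $u=\one_{\Lambda\le\nu}u$.}
\end{equation}
Then $\|e^{-10\kappa\Lambda}u\|_{\HH^0}\le C'\|u\|_{L^2(\C_{T+T_1})}$ for all $u\in\HH^0$.
\end{thm}

Hypothesis \eqref{lowfreq} is the form that \eqref{cond} takes for waves of bounded frequency. It is essential that $\kappa_0$ does not depend on $T$.

Finally, neither the rate $1/T$ nor the large time in Theorem \ref{thm_flat} is an artefact of the proof.

\begin{prop}[Optimality]\label{prop_opt}
Let $\M=\R^n/\Z^n$ and $\omega=B(0,r)$ with $r$ small. There is $c=c(n)>0$ such that:
\begin{enumerate}[label=(\alph*)]
\item if \eqref{uncond} holds for some $T\ge1$, then $\theta\ge c/T$;
\item if a nonzero analytic wave is reachable from $\C_T$, then $T\ge c\,r^{1-n}$.
\end{enumerate}
\end{prop}

Here $\mathcal L(\M,\omega)\le\sqrt n/2$ and the geometric control time is infinite. Spectral controllability therefore has a critical time of its own, strictly between these two. We do not determine its exact value. We also do not characterize all pairs $(\M,\omega)$ for which \eqref{uncond} holds, and our arguments use the analyticity of the metric in an essential way.

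\subsection{Idea of the proof and plan of the paper}

The proofs in \cite{Tat95,LL19,FO25a} regularize $u$ with a Gaussian in time. The Gaussian has to be cut off to fit into $\C_T$. The error is exponentially small but not analytic, so it involves arbitrarily high frequencies of $u$. This is where the a priori bound enters.

We cut off with the indicator function of a space-time body $K$ with analytic boundary. The error is then a wave whose analytic singularities lie only on the rays issued from the points where $\p K$ is characteristic. Under the return property these rays come back to the interior of $K$, where a second control absorbs them. That control must be cut off too, but it emits along \emph{the same} rays, and the operator describing the new emission is compact. A Neumann series thus removes all analytic singularities, and only an exponentially weak norm of $u$ is left in the error.

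Conversely, the first front emitted by a control is always singular. We show that it contains a singular ray from any given family of rays that crosses $\omega$ like a plane wave. If no ray of the family comes back, the final state cannot be analytic. The use of analytic singularities in the control of waves goes back to Lebeau \cite{Leb92}.

Section \ref{sec_abs} contains the absorption argument, and Section \ref{sec_unc} the proof of Theorem \ref{thm_gen}. In Section \ref{sec_torus} we verify \eqref{lowfreq} on tori. The obstruction is proved in Section \ref{sec_obs}, and the remaining results in Section \ref{sec_app}. Two microlocal lemmata are proved in Appendix \ref{app}.

\section{Absorbing the front emitted by a cut-off}\label{sec_abs}

\subsection{Analytic wave front sets}

We denote by $\WF$ the analytic wave front set, and by $(t,x,\tau,\xi)$ the points of $T^*(\R\times\M)$. Bicharacteristics are null bicharacteristics of $\Box$, parametrized by $t$. Their projections to $\M$, called rays, are geodesics with unit velocity $-\xi^\sharp/\tau$. We use the following classical facts.

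\begin{enumerate}[label=(A\arabic*)]
\item Differential operators with analytic coefficients do not enlarge $\WF$, and elliptic ones preserve it. If $\Phi$ is an analytic map and no element of $\WF(w)$ is annihilated by $d\Phi^t$, then $\WF(\Phi^*w)\subset\Phi^*\WF(w)$ \cite[Theorems 8.5.1 and 8.6.1]{Hor90}.
\item The set $\WF(w)\setminus\WF(\Box w)$ lies in $\{\tau^2=|\xi|^2\}$. A segment of bicharacteristic which avoids $\WF(\Box w)$ is either contained in $\WF(w)$ or disjoint from it \cite{Hor71}. For solutions of the Dirichlet problem this remains true across a transversal reflection at an analytic boundary \cite{Sjo80}.
\item If a real $C^2$ function $\phi$ attains its maximum over $\supp w$ at $x$, and $d\phi(x)\ne0$, then $(x,\pm d\phi(x))\in\WF(w)$ \cite[Theorems 8.5.6 and 8.5.6$'$]{Hor90}.
\item For a tempered distribution $w$, one has $(z_0,\zeta_0)\notin\WF(w)$ if and only if the FBI transform
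$\mathcal T_\lambda w(z,\zeta)=\int e^{i\lambda(z-y)\cdot\zeta-\lambda|z-y|^2/2}w(y)\,dy$
is $O(e^{-c\lambda})$ for some $c>0$, uniformly near $(z_0,\zeta_0)$, as $\lambda\to\infty$ \cite[Section 6]{Sjo82}.
\item If $P$ is elliptic of order two with analytic coefficients and $\|P^kw\|_{L^2(W)}\le C^{k+1}(2k)!$ for all $k$, then $w$ is analytic in $W$ \cite{KN62}. On a closed $\M$, a function $w$ is analytic if and only if $e^{\theta\Lambda}w\in L^2$ for some $\theta>0$ \cite{See69}.
\end{enumerate}

For any wave $v$, the function $e^{-s\Lambda}v(t,x)$ is annihilated by the elliptic operator $\p_t^2+2\p_s^2+\Delta$. Hence
\begin{equation}\label{poisson}
e^{-s\Lambda}v(t,x)\ \text{ is analytic in $(s,t,x)$ for $s>0$ and $x$ in the interior of $\M$.}
\end{equation}
In particular, analytic waves are analytic functions in the interior.

\emph{Until the end of Section \ref{sec_unc}, $\M,\omega,\omega_0$ are as in Theorem \ref{thm_gen}.} By (A5), a wave is analytic exactly when its $\WF$ is empty. We write $v\equiv v'$ if $v-v'$ is an analytic wave. Since $Ef$ is the difference of the forward and backward solutions of $\Box w=f$, (A2) gives
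\begin{equation}\label{WFE}
\WF(Ef)\subset\text{the union of the bicharacteristics that meet }\WF(f).
\end{equation}

\subsection{The cut-off}

\begin{lem}\label{lem_K}
There exist $L>0$, a compact interval $I\supset[-1,1]$, an open set $\omega_1\Supset\omega_0$ and an analytic function $\rho$ on $\R\times\M$, with $d\rho\ne0$ on $\{\rho=0\}$, such that:
\begin{enumerate}[label=(\alph*)]
\item $K=\{\rho\ge0\}$ is a compact subset of $[-L,L]\times\omega$, and $K_0=I\times\overline{\omega_1}$ lies in its interior;
\item every bicharacteristic that meets the conormal bundle of $\p K$ passes over $I\times\omega_1$.
\end{enumerate}
\end{lem}

\begin{proof}
By the return property and compactness, we can find $0<\ell_0<\ell_1$, an open set $\omega_1$ with $\omega_0\Subset\omega_1\Subset\omega$, and an open neighborhood $\mathcal N\subset S\M$ of the set of exterior unit normals of $\p\omega$, such that every geodesic issued from $\mathcal N$ lies in $\omega_1$ at some time in $[\ell_0,\ell_1]$.

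Take a smooth defining function of $\omega$, subtract a small constant, and approximate it in $C^1$ by an analytic function $\varphi$. We can arrange that $\varphi\le1$, that $\varphi>0$ on $\overline{\omega_1}$, that $\{\varphi\ge0\}\subset\omega$, and that on $\{\varphi=0\}$ one has $\nabla\varphi\ne0$ and $-\nabla\varphi/|\nabla\varphi|\in\mathcal N$. Set
\[
L=\ell_1+1,\qquad I=[-L+\ell_0,L-\ell_0],\qquad\rho(t,x)=\varphi(x)-(t/L)^{2N}.
\]
Then $d\rho\neq0$ on $\{\rho=0\}$, and (a) holds when the integer $N$ is large.

Let $(t,x)\in\p K$ be a point where $d\rho$ is characteristic. Then
\[
\varphi(x)=(|t|/L)^{2N},\qquad|\nabla\varphi(x)|=\frac{2N}L(|t|/L)^{2N-1}.
\]
Therefore $0\le\varphi(x)=|t||\nabla\varphi(x)|/(2N)\le C/N$. For $N$ large this implies $|\nabla\varphi(x)|\ge c>0$ and $-\nabla\varphi(x)/|\nabla\varphi(x)|\in\mathcal N$. The second equation then gives $L-1\le|t|\le L$. If $t<0$, then $\p_t\rho>0$ and the corresponding ray has velocity $-\nabla\varphi/|\nabla\varphi|$. It is thus in $\omega_1$ at some time in $[t+\ell_0,t+\ell_1]\subset I$. The case $t>0$ follows by reversing time.
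\end{proof}

Let $\Sigma$ be the union of the bicharacteristics in (b). It is a closed conic set, invariant under $(\tau,\xi)\mapsto(-\tau,-\xi)$. We also set
\[
\Omega=(-L-1,L+1)\times\M,\qquad W=(\R\times\M)\setminus K_0 .
\]
The closure of $\Omega\setminus K$ is a compact subset of $W$. If $a$ is analytic in $W$, then by (A1) the set $\WF(\one_{\Omega\setminus K}a)$ is conormal to $\p K\cup\p\Omega$. As $\p\Omega$ is non-characteristic, \eqref{WFE} yields
\begin{equation}\label{emit}
\WF\big(E(\one_{\Omega\setminus K}a)\big)\subset\Sigma\qquad\text{for every $a$ analytic in $W$.}
\end{equation}

\subsection{The absorption}

\begin{prop}\label{prop_abs}
There exist an even integer $s>0$ and a bounded linear map $F:\HH^1\to L^2(\R;H^{-s}(\M))$ such that $\supp Fv\subset K$ for all $v$, and $EFv\equiv v$ whenever $\WF(v)\subset\Sigma$.
\end{prop}

\begin{proof}
For $(x,\xi)\in T^*\M\setminus0$, let $b_{x,\xi}$ be the bicharacteristic through $(0,x,|\xi|,\xi)$, and let $\Sigma_+=\{(x,\xi):b_{x,\xi}\subset\Sigma\}$. By Lemma \ref{lem_K} and compactness there are $t_1,\dots,t_J\in I$ such that the open conic sets
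\[
O_j=\{(x,\xi):b_{x,\xi}\text{ lies over $\omega_1$ at time }t_j\}
\]
cover $\Sigma_+$. Let $O_0$ be the complement of $\Sigma_+$, and let $Q_0,\dots,Q_J$ and $s$ be given by Lemma \ref{lem_part}.

\medskip\noindent\textbf{A source that is analytic in $W$.}
Let $v\in\HH^0$. Up to an affine function of $t$ we have $v=v_++v_-$, where $v_\pm=e^{\pm it\Lambda}w_\pm$ and $w_\pm\in L^2$ have mean zero. Put $z_j=Q_j\Lambda^{3/2}w_+$ for $0\le j\le J$, and
\[
h_j(t)=\frac{2i}{\sqrt\pi}\,e^{it\Lambda-(t-t_j)^2\Lambda}z_j,\qquad1\le j\le J .
\]
We claim that $h_j$ is analytic outside $\{t_j\}\times\omega_1$. For $t\ne t_j$ this follows from \eqref{poisson}. Let $x\notin\omega_1$. Since $\WF(z_j)\subset O_j$, Lemma \ref{lem_half} shows that $e^{it\Lambda}z_j$ is analytic near $(t_j,x)$. It therefore has an extension $V(\zeta,y)$ which is analytic near $(t_j,x)$ in $\mathbb C\times\M$ and holomorphic in $\zeta$. After testing in $y$, the functions $V(\zeta,\cdot)$ and $e^{i\zeta\Lambda}z_j$ are holomorphic for $\operatorname{Im}\zeta>0$, continuous up to the real axis, and equal on it. So they coincide. Hence $h_j$ is a constant multiple of $V(t+i(t-t_j)^2,y)$ near $(t_j,x)$, which proves the claim.

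Next we compute $E(\one_\Omega h_j)$. Its component on the eigenspace $\Lambda=\lambda>0$ is that of $z_j$ multiplied by
\[
\frac1{\sqrt\pi\lambda}\Big(e^{it\lambda}\int_{-L-1}^{L+1}e^{-\lambda(t'-t_j)^2}dt'
-e^{-it\lambda}\int_{-L-1}^{L+1}e^{2i\lambda t'-\lambda(t'-t_j)^2}dt'\Big).
\]
The first integral is $\sqrt{\pi/\lambda}+O(e^{-\lambda})$, and the second is $O(e^{-\lambda})$. Thus $E(\one_\Omega h_j)\equiv\Lambda^{-3/2}e^{it\Lambda}z_j$, where negative powers of $\Lambda$ are taken to vanish on constants. Summing over $j\geq1$,
\begin{equation}\label{sumh}
E\Big(\one_\Omega\sum_{j\ge1}h_j\Big)\equiv v_+-\Lambda^{-3/2}e^{it\Lambda}z_0 .
\end{equation}
Suppose that $\WF(v)\subset\Sigma$. By Lemma \ref{lem_half} we have $\WF(v_\pm)\subset\{\pm\tau>0\}$, so that $\WF(v_\pm)\subset\Sigma$. The same lemma gives $\WF(\Lambda^{3/2}w_+)\subset\Sigma_+$. Then $z_0$ is analytic, and so is the last term of \eqref{sumh}.

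We treat $v_-$ by applying the construction to $\overline{v_-}$ and conjugating the result. Adding the two sources gives a bounded linear map $H:\HH^0\to L^\infty(\R;H^{-s})$ such that
\begin{equation}\label{propH}
Hv\text{ is analytic in $W$ for all $v$},\qquad E(\one_\Omega Hv)\equiv v\ \text{ if }\WF(v)\subset\Sigma .
\end{equation}

\medskip\noindent\textbf{Cutting off and iterating.}
The restriction of $Hv$ to $\Omega\setminus K$ belongs to $L^2$ for every $v\in\HH^0$. By the closed graph theorem it depends boundedly on $v$. Set
\[
Gv=\one_\Omega Hv-\one_{\Omega\setminus K}Hv,\qquad Rv=E(\one_{\Omega\setminus K}Hv).
\]
Then $G:\HH^0\to L^2(\R;H^{-s})$ and $R:\HH^0\to\HH^1$ are bounded, and $\supp Gv\subset K$. By \eqref{emit} and \eqref{propH},
\[
\WF(Rv)\subset\Sigma\ \text{ for all $v$},\qquad EGv\equiv v-Rv\ \text{ if }\WF(v)\subset\Sigma .
\]
Let $\Pi=\one_{\Lambda>\nu}$, with $\nu$ so large that $R\Pi$ has norm less than one on $\HH^1$. We define
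\[
F=G\Pi(1-R\Pi)^{-1}.
\]
Let $\WF(v)\subset\Sigma$ and $v'=(1-R\Pi)^{-1}v$. Since $v'=v+R\Pi v'$, we have $\WF(v')\subset\Sigma$. The same holds for $\Pi v'$, because $\Pi v'\equiv v'$. Consequently
\[
EFv\equiv\Pi v'-R\Pi v'\equiv v'-R\Pi v'=v.\qedhere
\]
\end{proof}

\section{The unconditional estimate}\label{sec_unc}

\subsection{Observing the Gaussian regularization}

As in \cite{LL19,FO25a}, we use the regularization $u_\mu=e^{-D_t^2/\mu}u$. For a wave this equals $e^{-\Lambda^2/\mu}u$. The point of the next proposition is the norm in the last term.

\begin{prop}\label{prop_key}
There exist $C,c_0>0$ and $\theta_0\in(0,\frac12]$ such that, for all $\mu\ge1$ and all waves $u$ with bounded spectrum,
\[
\|u_\mu(0)\|_{L^2(\omega_0)}\le C\mu^{1/4}\|u\|_{H^s(-L,L;L^2(\omega))}+Ce^{-c_0\mu}\|e^{-\theta_0\Lambda}u\|_{\HH^0}.
\]
\end{prop}

\begin{proof}
Let $\delta=\min(1,\dist(\omega_0,\M\setminus\omega_1))$ and $\ve=\delta/8$. Let $\mathcal B$ be the Banach space of functions on $W$ with
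\[
\|a\|_{\mathcal B}=\sup_{j,k\ge0}\frac{\ve^{j+2k}}{j!\,(2k)!}\|\p_t^j\Delta^ka\|_{L^2(W)}<\infty .
\]
By (A5) with $P=\p_t^2+\Delta$, its elements are analytic in $W$. For $a\in\mathcal B$ put
\[
v(a)=E(\one_{\Omega\setminus K}a),\qquad r(a)=v(a)-EFv(a).
\]
By \eqref{emit} and Proposition \ref{prop_abs}, $r(a)$ is an analytic wave. The map $r$ is linear and continuous from $\mathcal B$ to $\HH^{1-s}$. Hence the sets $\{a:\|e^{\Lambda/k}r(a)\|_{\HH^1}\le k\}$, $k\ge1$, are closed, convex and symmetric, and they cover $\mathcal B$. Baire's theorem gives $\theta_0\in(0,\frac12]$ and $C$ such that
\begin{equation}\label{baire}
\|e^{\theta_0\Lambda}r(a)\|_{\HH^1}+\|Fv(a)\|_{L^2(\R;H^{-s})}\le C\|a\|_{\mathcal B}.
\end{equation}

Let $g\in L^2(\omega_0)$ have norm one. Set $G_\mu(t)=\sqrt{\mu/2\pi}\,e^{-\mu t^2/2}$ and
\[
a_\mu(t,\cdot)=G_\mu(t)\,e^{-\Lambda^2/2\mu}g .
\]
Then $\iint a_\mu u=\int g\,u_\mu(0)$, and
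\[
\p_t^j\Delta^ka_\mu(t,\cdot)=\int_\R G_\mu^{(j)}(t)\,G_\mu^{(2k)}(t')\cos(t'\Lambda)g\,dt' .
\]
At a point $(t,x)\in W$, either $|t|>1$ or $x\notin\overline{\omega_1}$. By finite speed of propagation, only the region $t^2+t'^2\ge\delta^2$ contributes to the integral at such a point. Cauchy's inequality on circles of radius $\ve$ gives
\[
|G_\mu^{(j)}(t)|\le j!\,\ve^{-j}\sqrt\mu\,e^{2\ve^2\mu-\mu t^2/4}.
\]
It follows that
\begin{equation}\label{amu}
\|a_\mu\|_{\mathcal B}\le C\mu\,e^{4\ve^2\mu-\delta^2\mu/8}\le Ce^{-\delta^2\mu/20}.
\end{equation}

We now split $\R\times\M$ into $K$, $\Omega\setminus K$ and the complement of $\Omega$. By \eqref{duality},
\[
\int g\,u_\mu(0)=\iint_Ka_\mu u+\langle Fv(a_\mu),u\rangle+\sigma(r(a_\mu),u)+\iint_{|t|>L+1}a_\mu u .
\]
The first term is at most $C\mu^{1/4}\|u\|_{L^2(K)}$. For the second, take $\chi\in C_0^\infty(\omega)$ equal to one near the projection of $K$. By \eqref{baire}, \eqref{amu} and interior elliptic regularity, this term is at most
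\[
C\|\chi u\|_{L^2(-L,L;H^s)}\le C\sum_{k\le s/2}\|\Delta^ku\|_{L^2(\C_L)}\le C\|u\|_{H^s(-L,L;L^2(\omega))},
\]
since $\Delta^ku=\p_t^{2k}u$. The third term is at most $Ce^{-\delta^2\mu/20}\|e^{-\theta_0\Lambda}u\|_{\HH^0}$, again by \eqref{baire} and \eqref{amu}. Finally $e^{-\lambda^2/2\mu}\le e^{\theta_0^2\mu/2}e^{-\theta_0\lambda}$, so the fourth term is at most
\[
Ce^{\mu/8}\|e^{-\theta_0\Lambda}u\|_{\HH^0}\int_{|t|>1}|t|\,G_\mu(t)\,dt\le Ce^{-\mu/8}\|e^{-\theta_0\Lambda}u\|_{\HH^0}.
\]
Taking the supremum over $g$ concludes the proof.
\end{proof}

\subsection{Summing over frequencies}

\begin{proof}[Proof of Theorem \ref{thm_gen}]
Set $T_1=L+1$ and $\kappa_0=\frac19\min(\theta_0,\sqrt{c_0/2})$. Assume \eqref{lowfreq} and let $\theta=9\kappa$. Constants may now depend on $T$ and $\kappa$, but not on $\mu$ or $u$. By density we may assume that $u$ has bounded spectrum. Write
\[
X=\|e^{-\theta\Lambda}u\|_{\HH^0},\qquad\mathcal O=\|u\|_{H^s(-T-L,T+L;L^2(\omega))}.
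\]
Proposition \ref{prop_key}, applied to the time translates of $u$, gives
\[
\|u_\mu\|_{L^2((-T,T)\times\omega_0)}\le C\mu^{1/4}\mathcal O+Ce^{-2\theta^2\mu}X .
\]
Let $\nu=2\theta\mu$. For $\lambda>\nu$ we have $\lambda^2/\mu\ge\theta\lambda+\theta\nu$. Hence $\|\one_{\Lambda>\nu}u_\mu\|_{\HH^0}\le e^{-2\theta^2\mu}X$. We apply \eqref{lowfreq} to $\one_{\Lambda\le\nu}u_\mu$. Since $\kappa\nu=2\theta^2\mu/9$, we obtain
\begin{equation}\label{umu}
\|u_\mu\|_{\HH^0}\le C\mu^{1/4}e^{2\theta^2\mu/9}\mathcal O+Ce^{-\theta^2\mu}X .
\end{equation}

Let $\mu_0\geq1$ be an integer. If $\lambda\le\theta\mu_0/2$, then $e^{-\theta\lambda}\le e^{-\lambda^2/\mu_0}$. Otherwise there is an integer $\mu\ge\mu_0$ with $|\lambda-\theta\mu/2|\le\theta/2$, and then
\[
e^{-\theta\lambda}=e^{(\lambda-\theta\mu/2)^2/\mu}e^{-\theta^2\mu/4}e^{-\lambda^2/\mu}\le2e^{-\theta^2\mu/4}e^{-\lambda^2/\mu}.
\]
Using \eqref{umu} and $\frac29<\frac14$, we find
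\[
X\le\|u_{\mu_0}\|_{\HH^0}+2\sum_{\mu\ge\mu_0}e^{-\theta^2\mu/4}\|u_\mu\|_{\HH^0}\le C(\mu_0)\,\mathcal O+Ce^{-\theta^2\mu_0}X,
\]
where the last constant is independent of $\mu_0$. For $\mu_0$ large this gives $X\le C\mathcal O$.

It remains to remove the time derivatives from $\mathcal O$. Let $\beta=e^{-t}\one_{[0,1/s]}$. Then $\beta'$ is a measure, and $|\hat\beta(\tau)|\ge c\langle\tau\rangle^{-1}$ on $\R$. We apply the estimate just proved to the $s$-fold time convolution $\beta*\dots*\beta*u$. This yields
\[
\|\langle\Lambda\rangle^{-s}e^{-9\kappa\Lambda}u\|_{\HH^0}\le C\|u\|_{L^2(\C_{T+L+1})}.
\]
The zero mode is included, because convolution with $\beta$ is invertible on affine functions. The theorem follows from $e^{-\kappa\lambda}\le C\langle\lambda\rangle^{-s}$.
\end{proof}

\section{The low frequency estimate on tori}\label{sec_torus}

We now prove that on a flat torus \eqref{lowfreq} holds with $\kappa=O(1/T)$. The argument follows the approach of Kahane \cite{Kah62}, Jaffard \cite{Jaf90} and Komornik \cite{Kom92} to the Schr\"odinger and plate equations: we isolate one frequency by convolving measures of small support, and argue by induction on the dimension. For quantitative results on the Schr\"odinger equation see also \cite{LY26}.

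\subsection{Lattice points in thin shells}

For a finite measure $f$ we write $\|f\|$ for its total variation and $\hat f(k)=\int e^{ik\cdot x}df(x)$.

\begin{lem}\label{lem_shell}
Let $\Gamma$ be a full lattice in $\R^d$, $d\ge0$, and let $r,\ve>0$. There exists $A>0$ with the following property. For all $a\in\R^d$ and $w\ge1$ there is a measure $f$ supported in $\overline B(0,r)$ such that
\[
\|f\|\le e^{Aw},\qquad\hat f(0)=1,\qquad\sum_{k\in S\setminus0}|\hat f(k)|\le\ve,
\]
where $S=\{k\in\Gamma:\big||k|^2+a\cdot k\big|\le w^2\}$.
\end{lem}

\begin{proof}
For $d=0$ take the Dirac mass. Let $d\ge1$ and assume the result in dimension $d-1$. Let $\Gamma^*=\{m:m\cdot\Gamma\subset\Z\}$. We use two building blocks.

First, let $m\in\Gamma^*$, $0<\ell\le1$, and let $J\ge1$ be an integer. With $\delta=\ell/2J$, define a measure $p_{m,J,\ell}$ by
\[
\hat p_{m,J,\ell}(k)=\prod_{0<|j|\le J}\frac{1-e^{i\delta(m\cdot k-j)}}{1-e^{-i\delta j}} .
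\]
It is supported on the segment $[0,\ell m]$. For $k\in\Gamma$, its transform equals $1$ if $m\cdot k=0$, and vanishes if $0<|m\cdot k|\le J$. Moreover
\[
\|p_{m,J,\ell}\|\le(\pi/\delta)^{2J}(J!)^{-2}\le(18/\ell)^{2J}.
\]
For real $J\ge0$ we use the integer part of $J$, and $p_{m,0,\ell}$ is the Dirac mass at $0$.

Second, for $\rho$ large let $N=\lfloor r\rho/9d\rfloor$. Let $q_\rho$ be the $N$-fold convolution of the uniform probability measure on the centered cube of half side $r/(3\sqrt dN)$. It is supported in $\overline B(0,r/3)$, and $|\hat q_\rho(k)|\le(\rho/3|k|)^N$. Hence there are $c,\rho_0>0$, depending only on $\Gamma$ and $r$, such that
\begin{equation}\label{tail}
\sum_{k\in\Gamma,\,|k|>\rho}|\hat q_\rho(k)|\le e^{-c\rho},\qquad\rho\ge\rho_0 .
\end{equation}

\medskip\noindent\textbf{Choice of the constants.}
By Minkowski's theorem there is $C_\Gamma\ge1$ with the following property. If $0<\eta\le1$ and $Q=C_\Gamma\eta^{1-d}$, then for every unit vector $e$ there is $m\in\Gamma^*\setminus0$ with
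\begin{equation}\label{mink}
m=\alpha e+m',\qquad|\alpha|\le Q,\qquad|m'|\le\eta .
\end{equation}
Put $\ell=\min(1,r/6Q)$, and fix $\eta$ so small that $4\eta\log(18/\ell)\le c/2$. There are finitely many $m\in\Gamma^*\setminus0$ with $|m|\le2Q$. Let $A'$ be the largest of the constants given by the induction hypothesis for the lattices $\Gamma\cap m^\perp\subset m^\perp$, with parameters $r/3$ and $\ve/2$. Fix $B\ge\max(1,\rho_0)$ such that $e^{(A'-cB/2)w}\le\ve/2$ for all $w\ge1$. Finally, set $M=2QB/\eta$.

\medskip\noindent\textbf{The case $|a|\le Mw$.}
Here $|k|\le(M+1)w$ on $S$. Take a basis $m_1,\dots,m_d$ of $\Gamma^*$. Let $J=(M+1)w\max|m_i|$ and $\ell'=\min(1,r/\sum|m_i|)$. The convolution of the measures $p_{m_i,J,\ell'}$ has the required properties, and its transform vanishes on $S\setminus0$.

\medskip\noindent\textbf{The case $|a|>Mw$.}
Take $m$ as in \eqref{mink} for $e=a/|a|$, and let $\rho=Bw$. If $k\in S$ and $|k|\le\rho$, then
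\[
|m\cdot k|\le Q\,\frac{w^2+\rho^2}{Mw}+\eta\rho\le2\eta\rho .
\]
Let $f'$ be the measure on $m^\perp$ given by the induction hypothesis for $w$ and the projection of $a$ to $m^\perp$. We set
\[
f=p_{m,2\eta\rho,\ell}*f'*q_\rho .
\]
It is supported in $\overline B(0,r)$, and it satisfies $\hat f(0)=1$ and $\|f\|\le e^{c\rho/2+A'w}$. Let $k\in S\setminus0$. If $m\cdot k=0$, then $|\hat f(k)|\le|\hat f'(k)|$, and these $k$ contribute at most $\ve/2$. If $m\cdot k\ne0$ and $|k|\le\rho$, then $\hat f(k)=0$. By \eqref{tail}, the remaining $k$ contribute at most $e^{A'w-c\rho/2}\le\ve/2$.
\end{proof}

\subsection{From shells to waves}

\begin{prop}\label{prop_torus}
Let $\M$ be a flat torus and let $\omega_0$ be open and nonempty. There is $A_1>0$ such that, for every $T>0$, \eqref{lowfreq} holds with $\kappa=A_1/T$.
\end{prop}

\begin{proof}
We may assume that $\omega_0$ contains an embedded ball $B(0,3r)$. Let $\Gamma$ be the lattice of frequencies, and let $\nu,w\ge1$. Consider $g=\sum c_ke^{ik\cdot x}$, where $|k|\le\nu$ and $|k|^2$ ranges over an interval of length at most $w^2$. We claim that
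\begin{equation}\label{shell}
\|g\|_{L^2(\M)}\le C\nu^{n/2}e^{Aw}\|g\|_{L^2(\omega_0)} .
\end{equation}
Indeed, choose $k_0$ with $|c_{k_0}|$ maximal, and take $f$ from Lemma \ref{lem_shell} with $a=2k_0$ and $\ve=\frac12$. Let $\tilde f$ be its convolution with the uniform probability density on $B(0,r)$. Then
\[
\tfrac12|c_{k_0}|\le\Big|\int g(x)e^{-ik_0\cdot x}\tilde f(x)\,dx\Big|\le Ce^{Aw}\|g\|_{L^2(\omega_0)} .
\]
This proves \eqref{shell}, as there are $O(\nu^n)$ frequencies.

Now let $u=\one_{\Lambda\le\nu}u$ with $\nu\ge T$. Let $N=\lceil B\nu/T\rceil$, where $B\ge1$ will be chosen below. Let $\beta$ be the convolution of $\one_{[-T/2,T/2]}$ with $N$ copies of the uniform probability density on $[-T/4N,T/4N]$. Then $\beta=1$ on $[-T/4,T/4]$, $\supp\beta\subset[-T,T]$, and $|\beta^{(j)}|\le(4N/T)^j$ for $0\le j\le N$. With $h=12N/T$, Plancherel's theorem gives
\begin{equation}\label{betatail}
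\|\hat\beta\|_{L^2(|\tau|>h)}+\|\widehat{t\beta}\|_{L^2(|\tau|>h)}\le C_Te^{-N}.
\end{equation}
Let $U(\tau)$ be the Fourier transform of $\beta u$ in time, and let $U'(\tau)=\one_{|\Lambda-|\tau||\le h}U(\tau)$. Expanding $u$ in modes, we see from \eqref{betatail} that $\|U-U'\|_{L^2(\R\times\M)}\le C_Te^{-N}\|u\|_{\HH^0}$.

On the spectrum of $U'(\tau)$, the quantity $|k|^2$ varies by at most $4\nu h\le96B\nu^2/T^2$. We apply \eqref{shell} to $U'(\tau)$ with $w=10\sqrt B\nu/T$ and take the $L^2$ norm in $\tau$. This gives
\[
\|u\|_{\HH^0}\le C_T\|\beta u\|_{L^2(\R\times\M)}\le C_T\nu^{n/2}e^{10A\sqrt B\nu/T}\Big(\|u\|_{L^2((-T,T)\times\omega_0)}+e^{-B\nu/T}\|u\|_{\HH^0}\Big).
\]
Fix $B>100A^2$. For $\nu$ large the last term is absorbed, and \eqref{lowfreq} follows with $A_1=B$. The estimate for the remaining bounded range of $\nu$ is a consequence of the one for large $\nu$.
\end{proof}

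\section{The obstruction}\label{sec_obs}

Let $p$ be an interior point of $\M$ and let $\omega=B(p,r)$. We take $r$ so small that $B(p,25r)$ is a geodesically convex ball in the interior, on which normal coordinates distort lengths by at most $10\%$.

Suppose that $\phi$ is a $C^2$ function with $|\nabla\phi|=1$. Its gradient lines are geodesics, and $\phi$ increases at unit rate along them. We denote by $\gamma_x$ the ray with $\gamma_x(0)=x$ and $\dot\gamma_x(0)=\nabla\phi(x)$. In the ellipse, rays are continued by reflection, and all reflections are transversal.

\begin{prop}\label{prop_obs}
Let $\M$ be closed or an ellipse. Suppose that $\phi\in C^2(B(p,25r))$ satisfies $|\nabla\phi|=1$ and
\begin{equation}\label{escape}
\gamma_x(t)\notin\overline\omega\qquad\text{for all $x\in\overline\omega$ and }2r<t\le2T .
\end{equation}
Then no nonzero analytic wave is reachable from $\C_T$.
\end{prop}

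\begin{proof}
Suppose that $\Box w=f\in L^2(\C_T)$, that $w=0$ for $t<-T$, and that $w$ equals a nonzero analytic wave for $t>T$. Let $Y=\M\setminus\overline\omega$ and
\[
t_0=\sup\{t:w=0\text{ on }(-\infty,t)\times Y\}\in[-T,T].
\]
Let $S_t$ be the support of the pair $(w(t),\p_tw(t))$. We have $S_{t_0}\subset\overline\omega$, so by finite speed of propagation
\begin{equation}\label{fsp}
S_t\subset\overline B(p,r+t-t_0),\qquad t_0\le t\le t_0+10r .
\end{equation}
Let $m=\max_{\overline\omega}\phi=\phi(p)+r$. The set $O=\{\phi>m\}$ is an open subset of $Y$ which contains $\gamma_p(2r)$.

\medskip\noindent\textbf{The wave reaches $O$ quickly.}
We claim that $S_{t_1}$ meets $O$ for some $t_1\in[t_0,t_0+10r]$. Otherwise $w=0$ on $(-\infty,t_0+10r)\times O$. Since $\Box w=0$ on $\R\times Y$, the Holmgren--John theorem \cite{Joh49} (see also \cite{LL23}) implies that $w$ vanishes near $(t,x)$ whenever $x$ is joined to $O$ by a path in the interior of $Y$ of length less than $t_0+10r-t$.

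Every $x\in B(p,2r)\setminus\overline\omega$ is joined to $\gamma_p(2r)$ by such a path of length less than $9r$. Indeed, one moves radially to the sphere of radius $2r$ and then along this sphere, which is connected because $n\ge2$. Together with \eqref{fsp}, this gives $w=0$ on $(-\infty,t_0+r)\times Y$. This contradicts the definition of $t_0$.

\medskip\noindent\textbf{A singular ray.}
Let $x_1$ be a maximum point of $\phi$ on the compact set $S_{t_1}\subset\overline B(p,11r)$. Then $\phi(x_1)>m$, so $x_1\in Y$. By (A3), $(x_1,d\phi(x_1))$ belongs to $\WF(w(t_1))$ or to $\WF(\p_tw(t_1))$. By (A1) and (A2), $(t_1,x_1,\tau,d\phi(x_1))\in\WF(w)$ for $\tau=1$ or $\tau=-1$.

The corresponding ray $x(t)$ has $\dot x(t_1)=\pm\nabla\phi(x_1)$. For $t\in[t_0,t_1]$ it stays in $B(p,25r)$, and $\phi(x(t))=\phi(x_1)\pm(t-t_1)$. Since $w=0$ on $(-\infty,t_0)\times Y$, (A2) forces $x(t_2)\in\overline\omega$ for some $t_2\in[t_0,t_1)$. As $\phi(x(t_2))\le m<\phi(x_1)$, the sign is $+$. Thus $x(t)=\gamma_{x(t_2)}(t-t_2)$.

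\medskip\noindent\textbf{The singularity survives.}
Let $t_1\le t\le T$. If $t-t_2\le2r$, then $\phi(x(t))>m$, so $x(t)\notin\overline\omega$. Otherwise $2r<t-t_2\le2T$, and $x(t)\notin\overline\omega$ by \eqref{escape}. So the ray does not meet $\supp f$ after time $t_1$. By (A2), $w$ is singular along it at arbitrarily large times, which is a contradiction.
\end{proof}

\begin{lem}\label{lem_escape}
Let $\phi$ be $C^2$ near $p$ with $|\nabla\phi|=1$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $\gamma_p(t)\ne p$ for all $t>0$;
\item there are $t_*>0$ and a neighborhood $V$ of $p$ such that $\gamma_x(t)\notin V$ for all $x\in V$ and $t\ge t_*$.
\end{enumerate}
Then, for all small $r$, condition \eqref{escape} holds for every $T$.
\end{lem}

\begin{proof}
Fix a small $\delta>0$ such that $\phi$ is defined on $B(p,2\delta)$. Let $25r<\delta$ and $x\in\overline\omega$. For $2r<t\le\delta$ we have $\phi(\gamma_x(t))=\phi(x)+t>\phi(p)+r$, so $\gamma_x(t)\notin\overline\omega$. When $r$ is small, the same conclusion holds for $\delta\le t\le t_*$ by (a) and continuity, and for $t\ge t_*$ by (b).
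\end{proof}

\begin{remark}
The hypothesis of Proposition \ref{prop_obs} is directly opposed to the return property. If $D\subset\omega$ has smooth boundary and $x$ maximizes $\phi$ on $\overline D$, then $\gamma_x$ leaves $D$ orthogonally. If \eqref{escape} holds for all $T$, this ray never comes back to $D$.
\end{remark}

\section{Applications}\label{sec_app}

We can now prove the remaining statements of the introduction.

\begin{proof}[Proof of Theorem \ref{thm_flat}]
Waves in a box extend to a torus by odd reflection. Waves on a closed flat manifold lift to a torus which covers it finitely, by Bieberbach's theorem. Both operations commute with $\Lambda$ and multiply norms by a constant. So we may assume that $\M$ is a torus. Shrinking $\omega$, we may also assume that it is a small ball $B(p,r)$.

The geodesics normal to $\p\omega$ are the curves $p+te$ with $|e|=1$. A linear flow on a torus is recurrent, so each of them meets $\omega$ at arbitrarily large times. Thus $\omega$ has the return property.

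Let $\omega_0=B(p,r/2)$. Take $T_1,\kappa_0$ from Theorem \ref{thm_gen} and $A_1$ from Proposition \ref{prop_torus}. For $T\ge T_0=2\max(T_1,A_1/\kappa_0)$, estimate \eqref{lowfreq} holds in time $T/2$ with $\kappa=2A_1/T\le\kappa_0$. Theorem \ref{thm_gen} gives the result with $A=20A_1$. The statements on reachability follow from \eqref{duality}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_neg}]
By Proposition \ref{prop_obs}, for the first assertion it is enough to find a function $\phi$ as in Lemma \ref{lem_escape}.

\medskip\noindent\textbf{(i) The ellipse.}
A chord through one focus is reflected into a chord through the other. For the $j$-th such chord, let $\alpha_j\in(0,\pi)$ be the angle between the direction of motion and the vector from its focus to the other focus. The triangle formed by the foci and the next reflection point has angles $\alpha_j$ and $\pi-\alpha_{j+1}$ at the foci. If $\epsilon\in(0,1)$ is the eccentricity, the half-angle formula gives
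\[
\tan\frac{\alpha_{j+1}}2=\frac{1+\epsilon}{1-\epsilon}\tan\frac{\alpha_j}2 .
\]
Hence the chords converge to the major axis, locally uniformly in $\alpha_0\in(0,\pi)$.

It follows that the ray from a focus through $p$ has a last passage through $p$. This passage takes place on a chord through some focus $z$. We take $\phi(x)=\pm|x-z|$, with the sign matching the direction of motion. Then (a) holds by construction, and (b) holds by the locally uniform convergence.

\medskip\noindent\textbf{(ii) Nonpositive curvature.}
We refer to \cite{BGS85} for the standard facts used here. Let $\pi:\widetilde\M\to\M$ be the universal cover. Write $\widetilde\M=\R^k\times N$, where $\R^k$ is the Euclidean de Rham factor. Since $\M$ is not flat, $k<n$. Deck transformations respect this splitting. Each nontrivial one translates a geodesic, called an axis, by at least the length $\ell>0$ of the shortest closed geodesic.

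Some axis $c$ is not tangent to $\R^k$. Otherwise, the Euclidean part of every nontrivial deck transformation would translate a line by at least $\ell$, and so would move every point of $\R^k$ by at least $\ell$. Then $\pi_1(\M)$ would act freely and properly discontinuously on $\R^k$. The closed aspherical $n$-manifold $\M$ would be homotopy equivalent to a $k$-manifold, contradicting $H_n(\M;\Z/2)\ne0$.

Let $P$ be the union of the geodesics at bounded distance from $c$. It is closed and convex, and it splits isometrically as $\R\times P'$. We claim that it has empty interior. Otherwise the tangents to these geodesics form a parallel vector field on an open set. On a simply connected analytic manifold the local and global holonomy groups agree \cite[Chapter II, Section 10]{KoNo}, so this field extends to a global parallel field. It is then tangent to $\R^k$, and hence so is $c$, a contradiction. Therefore $\pi(P)$ is meagre.

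Let $p\notin\pi(P)$, and let $\gamma$ be the geodesic ray asymptotic to $c$ from a lift of $p$. Translating far away pieces of $\gamma$ back along $c$ by deck transformations, we obtain in the limit complete geodesics at bounded distance from $c$. So all limit points of $\pi(\gamma(t))$ as $t\to\infty$ lie in $\pi(P)$. In particular $\pi\circ\gamma$ eventually stays at a positive distance from $p$, and it has a last passage through $p$. We start $\gamma$ at this passage.

Near $p$, let $\phi$ be minus the Busemann function of $\gamma$, transported from a neighborhood of $\gamma(0)$. It is $C^2$ \cite{HI77}, it satisfies $|\nabla\phi|=1$, and (a) holds. The rays $\gamma_x$ lift to rays asymptotic to $\gamma$. By convexity of the distance, $\dist(\gamma_x(t),\gamma_p(t))\le\dist(x,p)$ for $t\ge0$. This gives (b).

\medskip\noindent\textbf{(iii) A hyperbolic closed geodesic $c$.}
The unit covectors whose orbits converge to that of $c$ form its stable manifold $\mathcal W$. It is a smooth, immersed, flow invariant Lagrangian submanifold of $T^*\M$, and the convergence is locally uniform on $\mathcal W$. The focal points of a Lagrangian family of geodesics are isolated along each geodesic. Hence the projection $\mathcal W\to\M$ is a local diffeomorphism somewhere, and its image contains an open set.

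By Sard's theorem the image contains a regular value $p$ which is not on $c$. An orbit of $\mathcal W$ passing over $p$ has a last passage over $p$. Near this passage, $\mathcal W$ is the graph of $d\phi$ for a smooth $\phi$ with $|\nabla\phi|=1$. Conditions (a) and (b) follow as in (i).

\medskip\noindent\textbf{The last assertion.}
Suppose that it fails for some $u$. Then $(0,e^{-\theta\Lambda}u)$ is not in the closure of $\{(u'|_{\C_T},e^{-\theta\Lambda}u'):u'\in\HH^0\}$ in $L^2(\C_T)\times\HH^0$. By the Hahn--Banach theorem there are $f\in L^2(\C_T)$ and $v\in\HH^1\setminus0$ such that $\iint fu'=\sigma(v,e^{-\theta\Lambda}u')$ for all $u'$. By \eqref{duality}, $Ef=e^{-\theta\Lambda}v$. This is a nonzero reachable analytic wave, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_rig}]
Theorem \ref{thm_flat} shows that (a) implies (b), and \eqref{duality} that (b) implies (c). By Theorem \ref{thm_neg}(ii), (c) implies (a).
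\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_opt}]
(a) For a large integer $N$, consider the Gaussian beam
\[
u(t,x)=\sum_{k\in\Z}(-1)^ke^{-Tk^2/N}e^{2\pi i(Nx_1+kx_2+t\sqrt{N^2+k^2})}.
\]
The term $k=0$ gives $\|e^{-\theta\Lambda}u\|_{\HH^0}\ge e^{-2\pi\theta N}$. By Poisson summation,
\[
u(t,x)=e^{2\pi iNx_1}\sum_{y\in x_2+\frac12+\Z}\int_\R e^{-T\eta^2/N+2\pi i(y\eta+t\sqrt{N^2+\eta^2})}d\eta .
\]
On $\C_T$ we have $|y|\ge\frac14$. We move the contour to $\eta=\alpha+ib\operatorname{sgn}y$, where $\alpha\in\R$ and $b=N/(200T)$. On this line $|\operatorname{Im}\sqrt{N^2+\eta^2}|\le2|\alpha|b/N$. So for $|t|\le T$ the real part of the exponent is at most
\[
-\frac{T\alpha^2}{2N}+\frac{80Tb^2}N-2\pi|y|b\le-\frac{T\alpha^2}{2N}-\pi|y|b .
\]
Hence $|u|\le C_T\sqrt Ne^{-\pi N/(800T)}$ on $\C_T$. Letting $N\to\infty$ in \eqref{uncond} gives $\theta\ge1/(1600T)$.

(b) We use Proposition \ref{prop_obs} with $\phi(x)=e\cdot x$, $|e|=1$. If \eqref{escape} fails, then $|te-m|\le2r$ for some $t\in(2r,2T]$ and some $m\in\Z^n\setminus0$. The set of such directions $e$ has measure at most
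\[
\sum_{0<|m|\le2T+1}C\Big(\frac r{|m|}\Big)^{n-1}\le C(T+1)r^{n-1}.
\]
If $r$ and $Tr^{n-1}$ are small enough, then \eqref{escape} holds for some $e$, and no nonzero analytic wave is reachable.
\end{proof}

\appendix

\section{Some lemmata}\label{app}

Here $\M$ is closed. Recall that $b_{x,\xi}$ is the bicharacteristic through $(0,x,|\xi|,\xi)$. The first lemma is standard, and we include a direct proof.

\begin{lem}\label{lem_half}
For $w\in\mathcal D'(\M)$ one has
\[
\WF(e^{it\Lambda}w)=\bigcup_{(x,\xi)\in\WF(w)}b_{x,\xi},\qquad\WF(\Lambda^{3/2}w)\subset\WF(w).
\]
Moreover, $\WF(e^{-it\Lambda}w)\subset\{\tau<0\}$.
\end{lem}

\begin{proof}
We may assume that $w$ has mean zero. Let $v=e^{it\Lambda}w$. We use (A4) in a chart, after multiplying by a cut-off in $x$. The integral in time in $\mathcal T_\lambda v(t,x,\tau,\xi)$ equals
\begin{equation}\label{fbi}
\sqrt{2\pi/\lambda}\;e^{it\Lambda}e^{-(\Lambda-\lambda\tau)^2/2\lambda}w .
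\end{equation}
This is exponentially small when $\tau<0$. By (A2), $\WF(v)\subset\{\tau=|\xi|\}$. Complex conjugation gives the last assertion.

If $(x,\xi)\in\WF(w)$, then $(0,x,|\xi|,\xi)\in\WF(v)$ by (A1) applied to the restriction to $t=0$. So $b_{x,\xi}\subset\WF(v)$ by (A2). Conversely, $v+e^{-it\Lambda}w=2E(\delta_0'\otimes w)$. By (A4), the points of $\WF(\delta'_0\otimes w)$ with $\xi\ne0$ satisfy $t=0$ and $(x,\xi)\in\WF(w)$. The reverse inclusion then follows from \eqref{WFE}.

Next, \eqref{fbi} shows that for $s\ge0$
\[
\mathcal T_\lambda(e^{-s\Lambda}v)(t,x,\tau,\xi)=e^{-\lambda s(\tau-s/2)}\,\mathcal T_\lambda v(t,x,\tau-s,\xi).
\]
Write $\sqrt\pi\,\Lambda^{-1/2}v=\int_0^\infty s^{-1/2}e^{-s\Lambda}v\,ds$, and consider a point outside $\WF(v)$ with $\tau>0$. For small $\delta>0$, the integral over $(0,\delta)$ has an exponentially small FBI transform near this point. The integral over $(\delta,\infty)$ is an analytic wave. Hence $\WF(\Lambda^{-1/2}v)\subset\WF(v)$. We conclude by the first assertion and the identity $\Lambda^{3/2}=-\Delta\Lambda^{-1/2}$.
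\end{proof}

\begin{lem}[Microlocal partition of unity]\label{lem_part}
Let $O_0,\dots,O_J$ be open conic sets covering $T^*\M\setminus0$. There exist an even integer $s>0$ and bounded operators $Q_j:H^{-2}(\M)\to H^{-s}(\M)$ such that, for all $w\in H^{-2}(\M)$,
\[
\sum_jQ_jw=w,\qquad\WF(Q_jw)\subset\WF(w)\cap O_j .
\]
\end{lem}

\begin{proof}
We reduce to the following Euclidean result \cite[Corollary 8.4.13 and its proof]{Hor90}. Let the closed cones $\Gamma_j$ cover $\R^d\setminus0$. Split the unit sphere $S$ into measurable sets $S_j\subset\Gamma_j$, and put
\[
m_j(\xi)=\int_{S_j}e^{\eta\cdot\xi}d\eta\Big/\int_Se^{\eta\cdot\xi}d\eta .
\]
Then $0\le m_j\le1$, $\sum m_j=1$, and $\WF(m_j(D)U)\subset\WF(U)\cap(\R^d\times\Gamma_j)$ for all tempered $U$.

This decomposition sees only directions, so we choose an embedding for which the direction determines the point. Embed $\M$ analytically in a Euclidean space \cite{Mor58}, and compose with $y\mapsto(y,y\otimes y)$. A tangent vector $X\neq0$ at $y$ is sent to $(X,X\otimes y+y\otimes X)$, which determines both $X$ and $y$. We thus have $\M\subset\R^d$, and tangent spaces at distinct points meet only at $0$.

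Identifying covectors with tangent vectors by the Euclidean product, we obtain a continuous, homogeneous and injective map $\iota:T^*\M\setminus0\to\R^d\setminus0$. The closed cones $\iota(O_j^c)$ have empty intersection. We can therefore choose closed cones $\Gamma_j$ covering $\R^d\setminus0$ with $\iota^{-1}(\Gamma_j)\subset O_j$.

Let $\pi$ be the nearest point projection from a tubular neighborhood onto $\M$, which is analytic. Let $\psi$ be a smooth cut-off supported in this neighborhood and equal to one near $\M$. Fix $k$ with $2k-2>d/2$, and set
\[
U=\psi\,\pi^*(1-\Delta)^{-k}w,\qquad Q_jw=(1-\Delta)^k\big((m_j(D)U)|_\M\big).
\]
By Sobolev embedding, $Q_j$ is bounded from $H^{-2}$ to $H^{-2k}$, and clearly $\sum Q_jw=w$. By (A1), the part of $\WF(U)$ over $\M$ consists of points $(x,\iota(x,\xi))$ with $(x,\xi)\in\WF(w)$. None of them is conormal to $\M$. For $m_j(D)U$, only those with $(x,\xi)\in O_j$ remain. Applying (A1) to the restriction to $\M$ concludes the proof.
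\end{proof}

\end{document}
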